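\documentclass[11pt,twoside]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,cite}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathscr H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\title{\textbf{On the Convergence Rate of Multiconfiguration Energies\\ in Atoms and Molecules}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the energy of a molecule is computed from $M$ orbitals, the error is commonly assumed to decay like $1/M$. For optimal orbitals and any number of electrons we prove this law and express its constant in terms of the pair density at contact. For electrons of equal spin the Pauli principle weakens the short-range part of the repulsion, and we obtain an $M^{-5/3}$ law, again with the exact constant.
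\end{abstract}

\section{Introduction}

Accurate computations in quantum chemistry expand the wave function in Slater determinants built from $M$ orbitals. The resulting error in the energy is observed to decay like $1/M$, and the standard extrapolation formulas rest on this observation \cite{HKKN,Shepherd}. The slow decay is attributed to the cusp that forms where two electrons meet, and electrons of equal spin are expected to contribute only at higher order \cite{KM}. We prove these statements for the best possible choice of orbitals and determine the constants.

The states of $N\geq2$ electrons belong to
$$
 \HH_f=\wedge^N L^2(\R^3;\C^q),
$$
where $q=2$, or $q=1$ if all spins are aligned. The Hamiltonian is
\begin{equation}\label{ham}
 H=-\Delta+\sum_{i}U(x_i)+\sum_{i<j}\frac1{|x_i-x_j|},\qquad U(x)=-\sum_k\frac{Z_k}{|x-R_k|},
\end{equation}
with finitely many nuclei. If $N<1+\sum_kZ_k$, then $E=\inf\sigma(H)$ is a discrete eigenvalue \cite{Zhislin}. By an \emph{orbital space} we mean a finite-dimensional subspace $\cV\subset H^1(\R^3;\C^q)$. The multiconfiguration energy of rank $M$ is
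\begin{equation}\label{EM}
 E_M=\inf_{\dim\cV\leq M}\ \inf\big\{\sprod{\Phi}{H\Phi}\mid \Phi\in\wedge^N\cV,\ \|\Phi\|=1\big\}.
\end{equation}
It is known that $E_M\to E$ \cite{Fr1,Lewin}. The problem is to find the rate.

Suppose for simplicity that the normalized ground state $\Psi$ is unique up to a phase. Let
$$
 n_\Psi(x,x')=N(N-1)\sum_{\rm spins}\int|\Psi(x,x',x_3,\dots,x_N)|^2\,dx_3\cdots dx_N
$$
be its pair density. For $q=2$, Theorem~\ref{thm:main} states that
\begin{equation}\label{law2}
 \lim_{M\to\infty}M(E_M-E)=\frac{2}{9\pi^2}\Big(\int\sqrt{n_\Psi(x,x)}\,dx\Big)^2 .
\end{equation}
For $q=1$ the pair density vanishes on the diagonal, and
\begin{equation}\label{law1}
 \lim_{M\to\infty}M^{5/3}(E_M-E)=\frac{48\pi^2}{5}\Big(\frac1{24\pi^3}\int_{\R^3}\int_{S^2}\nu_\Psi(x,\omega)^{3/8}\,d\omega\,dx\Big)^{8/3},
\end{equation}
where $\nu_\Psi(x,\omega)=\lim_{\rho\downarrow0}\rho^{-2}n_\Psi(x+\rho\omega/2,x-\rho\omega/2)$. The theorem also covers degenerate and excited levels. Since \eqref{EM} is an infimum over all orbital spaces, no basis set can do better than \eqref{law2} and \eqref{law1}.

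Our starting point is an idea of Griesemer and Hofacker \cite{GH}. To show that a potential of range $\eps$ hardly affects equal-spin fermions, they reduce the interaction to a single pair. They then combine the H\"older continuity of $H^2$-functions with the fact that odd functions vanish at the origin. We apply this argument to the part of the Coulomb potential at distances below $1/K$, where $K\sim M^{1/3}$ is the largest momentum that $M$ orbitals can resolve. It shows that the unresolved part of $\Psi$ is controlled by the $L^2$-norm of its trace on the collision plane, or of the trace of its normal derivative if $q=1$. This allows us to replace $\Psi$ by an explicit model, without any analysis of triple collisions. For the model we prove matching upper and lower bounds.

Let us compare with earlier work. The cusp conditions are due to Kato \cite{Kato} and to Pack and Byers Brown \cite{PB}. For two-electron atoms, the effect of the cusp on the expansion in angular momenta was found by Schwartz \cite{Schwartz} and analyzed in \cite{Hill,KM,Goddard}. These results concern a prescribed truncation that keeps infinitely many radial orbitals. The approximation rates in \cite{Ys,FHS} count expansion coefficients rather than orbitals. Friesecke showed that eigenfunctions of $H$ have infinite rank \cite{Fr2}.

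Closest to the present paper are Sobolev's asymptotic formulas for the eigenvalues of the one-particle density matrix and of the kinetic energy density operator \cite{So1,So2}, and their extension to wave functions vanishing at collisions \cite{FS}. Formal asymptotics for natural orbitals are given in \cite{CS}. The exponents $1/2$ and $3/8$ in \eqref{law2} and \eqref{law1} are those of the kinetic energy density operator, and a lower bound on $E_M-E$ of the correct order can be extracted from its eigenvalue asymptotics. That argument does not determine the asymptotics of $E_M$, for which one set of orbitals must serve all electrons in the energy norm. We are not aware of a previous proof of \eqref{law2} or \eqref{law1}, even for helium. Our proofs do not use \cite{So1,So2,FS}.

In Section~\ref{sec:pair} we isolate the part of an eigenfunction that is hard to approximate. Section~\ref{sec:conv} contains the main theorem and reduces it to a model cusp. Section~\ref{sec:ex} discusses examples, and the model is solved in Section~\ref{sec:model}.

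\section{The pair singularity}\label{sec:pair}

From now on $E<\inf\sigma_{\rm ess}(H)$ is any eigenvalue of $H$, and $\cE$ is its eigenspace. To treat both values of $q$ at once we set
$$
 (m,s,\ell)=\begin{cases}(2,\tfrac12,6)& q=2,\\ (3,\tfrac56,8)& q=1,\end{cases}
 \qquad\text{so that}\quad 3s=m-\tfrac12,\quad \ell=6s+3 .
$$
By $H^k$ we denote the Sobolev space on $\R^{3N}$ with values in $(\C^q)^{\otimes N}$, with no symmetry imposed, and $P_f$ is the orthogonal projection onto $\HH_f$. For $u\in H^1$ let
$$
 \sigma_M(u)=\inf\big\{\|u-\Phi\|_{H^1}\mid\Phi\in\cV^{\otimes N},\ \dim\cV\leq M\big\},\qquad
 D(u)=\limsup_{M\to\infty}M^s\sigma_M(u).
$$
Adding orbital spaces gives $\sigma_{M+M'}(u+v)\leq\sigma_M(u)+\sigma_{M'}(v)$. As for the asymptotics of singular values \cite{BS}, it follows that
\begin{equation}\label{quasi}
 D(u+v)\leq(1-\theta)^{-s}D(u)+\theta^{-s}D(v),\qquad0<\theta<1 .
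\end{equation}
We call $u$ \emph{negligible} if $D(u)=0$. Negligible functions form a vector space, and adding one does not change $D$. Moreover $D(P_fu)\leq D(u)$.

Eigenfunctions below the essential spectrum decay exponentially \cite{CT,Agmon}: there is $\eps>0$ with $e^{\eps\sum|x_i|}\Psi\in H^1$ for all $\Psi\in\cE$. Choose a real function $F$ on $\R^3$, smooth away from the nuclei, that equals $-\frac12Z_k|x-R_k|$ near $R_k$ and $-\eps|x|$ near infinity. Let
$$
 J=\prod_{i=1}^Ne^{F(x_i)},\qquad G=J(1-\Delta)^{-1}.
$$
Removing cusps by such a factor is a standard device \cite{HHS}. Since $J$ is a product, it does not increase the number of orbitals.

We measure singularities by the seminorm
$$
 [v]=\limsup_{K\to\infty}K^{m-3/2}\,\|1_{|\xi|>K}\,\hat v\|,\qquad v\in L^2 ,
$$
which vanishes on $H^{m-1}$. In the coordinates $r=x_1-x_2$, $X=(x_1+x_2)/2$, $y=(x_3,\dots,x_N)$ we define, for $\ph\in H^m$,
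$$
 \tr\ph=\ph|_{r=0}\quad(q=2),\qquad\tr\ph=\nabla_r\ph|_{r=0}\quad(q=1).
$$
The embedding $H^2(\R^3)\hookrightarrow C^{0,1/2}(\R^3)$, applied at fixed $X,y$, gives
\begin{equation}\label{holder}
 \|w(r,\cdot)-w(0,\cdot)\|\leq C\min(1,|r|^{1/2})\|w\|_{H^2},\qquad\|w(0,\cdot)\|\leq C\|w\|_{H^2}.
\end{equation}
In particular $\tr\ph\in L^2$. Part (b) of the next lemma is our version of the estimate of \cite{GH}.

\begin{lemma}\label{lm:short}
Let $\ph$ be antisymmetric in the particles $1$ and $2$.
\begin{itemize}
\item[(a)] If $q=1$ and $\ph\in H^2$, then $\ph/|r|\in H^1$.
\item[(b)] If $\ph\in H^m$, then $[\ph/|r|]\leq C\|\tr\ph\|$.
\item[(c)] If $q=1$ and $\kappa$ is a component of $(x_i-R_k)/|x_i-R_k|$, then $[\kappa w]\leq C\|w\|_{H^2}$ for all $w\in H^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Here $\ph$ is odd in $r$. The Poincar\'e inequality on spheres and Hardy's inequality give
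$$
 \int|r|^{-4}|\ph|^2\leq\tfrac12\int|r|^{-2}|\nabla_r\ph|^2\leq2\|\nabla_r^2\ph\|^2 .
$$
Also $|r|^{-1}\nabla\ph\in L^2$, by Hardy's inequality.

(b) Let $\beta(r)=\|\tr\ph\|+\min(1,|r|^{1/2})\|\ph\|_{H^m}$. We claim that
\begin{equation}\label{vanish}
 \|\nabla^j\ph(r,\cdot)\|\leq C|r|^{m-2-j}\beta(r),\qquad0\leq j\leq m-2 .
\end{equation}
For $q=2$ this is \eqref{holder}. For $q=1$, the function $\ph$ and its derivatives in $X,y$ are odd in $r$, so they vanish at $r=0$. Hence \eqref{holder} for $w=\nabla\ph$ gives the case $j=1$, and integration along rays gives the case $j=0$.

Let $\chi\in C_0^\infty(\R^3)$ equal $1$ for $|r|\leq1$ and $0$ for $|r|\geq2$. Write $1/|r|=V_1+V_2$ with $V_1=\chi(Kr)/|r|$. By \eqref{vanish},
$$
 \|V_1\ph\|^2\leq C\int_{|r|\leq2/K}|r|^{2m-6}\beta(r)^2\,dr\leq K^{3-2m}\big(C\|\tr\ph\|^2+o(1)\big).
$$
Since $|\nabla^jV_2|\leq C|r|^{-1-j}1_{|r|\geq1/K}$, the Leibniz rule, \eqref{vanish} and Hardy's inequality give
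\begin{align*}
 \|\nabla^{m-1}(V_2\ph)\|^2&\leq C\big\||r|^{-1}\nabla^{m-1}\ph\big\|^2+C\int_{|r|\geq1/K}|r|^{-4}\beta(r)^2\,dr\\
 &\leq CK\|\tr\ph\|^2+O(\log K).
\end{align*}
The part of $\ph/|r|$ with $|\xi|>K$ has norm at most $\|V_1\ph\|+CK^{1-m}\|\nabla^{m-1}(V_2\ph)\|$. This proves (b).

(c) Let now $r=x_i-R_k$ and split $\kappa=\kappa_1+\kappa_2$ with $\kappa_1=\chi(Kr)\kappa$. We have $\sup_r\|w(r,\cdot)\|\leq C\|w\|_{H^2}$ and $|\nabla^j\kappa_2|\leq C|r|^{-j}1_{|r|\geq1/K}$. For $K\geq1$ it follows as above that $\|\kappa_1w\|^2\leq CK^{-3}\|w\|_{H^2}^2$ and $\|\nabla^2(\kappa_2w)\|^2\leq CK\|w\|_{H^2}^2$.
\end{proof}

The seminorm controls the number of orbitals as follows.

\begin{lemma}\label{lm:rank}
For all $v\in L^2$ we have $D(Gv)\leq C[v]$.
\end{lemma}

\begin{proof}
For $t>0$ let $|v|_t=\|v\|+\sup_{K\geq1}K^t\|1_{|\xi|>K}\hat v\|$. It suffices to prove that
\begin{equation}\label{jackson}
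 \sigma_M(Gv)\leq C_tM^{-(t+1)/3}|v|_t .
\end{equation}
Indeed, given $\delta>[v]$, we can write $v=v_0+v_1$ with $\hat v_0$ compactly supported and $|v_1|_{m-3/2}\leq2\delta$. Then \eqref{jackson} with $t=m$ shows that $Gv_0$ is negligible, and with $t=m-3/2$ it gives $D(Gv_1)\leq C\delta$.

Suppose $|v|_t\leq1$ and let $w=(1-\Delta)^{-1}v$. For $K\geq1$, the part $w_K$ of $w$ with $|\xi|\leq K$ satisfies $\|w-w_K\|_{H^1}\leq K^{-t-1}$. Take $\eta\in C_0^\infty((-1,1)^3)$ whose integer translates have squares summing to $1$, and set $\eta_z=\prod_i\eta(x_i-z_i)$ for $z\in\mathbb Z^{3N}$.

Expand $\eta_zw_K$ in a Fourier series on the cube $z+(-\pi,\pi)^{3N}$. The coefficients are multiples of the values of $\hat\eta_z*\hat w_K$ at $\xi\in\mathbb Z^{3N}$. For $|\xi|>2K$ they are therefore $O(|\xi|^{-k})$ for every $k$, uniformly in $z$ and $K$. Hence the partial sum $S_z$ over $|\xi|\leq2K$ satisfies
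$$
 \|J\eta_z^2w-J\eta_zS_z\|_{H^1}\leq Ce^{-\eps|z|}K^{-t-1},
$$
and $J\eta_zS_z\in\cV_z^{\otimes N}$ for an orbital space of dimension at most $CK^3$.

We apply this with $K$ replaced by $K_z=Ke^{-\eps|z|/(2t+2)}$ if $K_z\geq1$. Otherwise we approximate $J\eta_z^2w$ by zero. In both cases the error is at most $Ce^{-\eps|z|/2}K^{-t-1}$. Summing over $z$, we approximate $Gv$ to within $CK^{-t-1}$ by means of $C\sum_zK_z^3\leq CK^3$ orbitals. This proves \eqref{jackson}.
\end{proof}

\begin{prop}\label{prop:pair}
Let $\Psi\in\cE$ and $\phi=\Psi/J$. Then $\phi\in H^m$, and
$$
 \Psi+\binom N2P_fG\big(\phi/|r|\big)\quad\text{is negligible.}
$$
\end{prop}

\begin{proof}
We know that $\phi\in H^1$. The function $U_0=U-\Delta F-|\nabla F|^2$ is smooth and bounded, with bounded derivatives. Since $\phi$ is antisymmetric, the interaction reduces to one pair, and the eigenvalue equation becomes
\begin{equation}\label{phi-eq}
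 (1-\Delta)\phi=-\binom N2P_f\frac{\phi}{|r|}+2\sum_i\nabla F(x_i)\cdot\nabla_i\phi+\Big(E+1-\sum_iU_0(x_i)\Big)\phi .
\end{equation}
The right side is in $L^2$ by Hardy's inequality, so $\phi\in H^2$. By Hardy's inequality again, the last two terms are then in $H^1$. If $q=1$, so is the first one, by Lemma~\ref{lm:short}(a). Thus $\phi\in H^m$.

We now apply $G$ to \eqref{phi-eq}. The left side becomes $\Psi$, and $G$ commutes with $P_f$. By Lemma~\ref{lm:rank}, terms in $H^{m-1}$ give negligible contributions. This finishes the proof for $q=2$.

For $q=1$ it remains to show that $G(\kappa w)$ is negligible for $\kappa$ as in Lemma~\ref{lm:short}(c) and $w\in H^2$. Indeed, $\nabla F(x_i)$ is a linear combination of such functions $\kappa$, up to a smooth function with bounded derivatives. Since $D(G(\kappa w))\leq C\|w\|_{H^2}$, and in view of \eqref{quasi}, we may assume that $w=w_1\otimes\dots\otimes w_N$ is a product of test functions. Let $i=1$, $w'=w_2\otimes\dots\otimes w_N$, and $h=(1-\Delta)^{-1}(\kappa w_1)\in H^2(\R^3)$. Then
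$$
 G(\kappa w)=J\,(h\otimes w')+G(h\otimes\Delta w').
$$
The first term requires only $N$ orbitals. The second one is negligible because $h\otimes\Delta w'\in H^2$.
\end{proof}

\section{The energy convergence}\label{sec:conv}

Let $P_0$ be the orthogonal projection onto $\cE$, let $P_-$ be the spectral projection of $H$ for $(-\infty,E)$, and let $n=1+\operatorname{rank}P_-$. We write $\mu_n(\cV)$ for the $n$th min-max value of the quadratic form of $H$ on $\wedge^N\cV$ and set
$$
 E_M=\inf_{\dim\cV\leq M}\mu_n(\cV)\geq E .
$$
For the lowest eigenvalue this is \eqref{EM}.

For $\Psi\in\cE$ we define the contact amplitude
$$
 a_\Psi=J|_{r=0}\,\tr(\Psi/J).
$$
It is a function of $X$ with values in $\cK=\cK_0\otimes\wedge^{N-2}L^2(\R^3;\C^q)$. Here $\cK_0=\C^3$ if $q=1$. If $q=2$, then $\cK_0\subset\C^2\otimes\C^2$ is the singlet space, by antisymmetry. With $c\in\cK$ we associate the polynomial $c(r)=c$ if $q=2$, and $c(r)=r\cdot c$ if $q=1$. By Proposition~\ref{prop:pair} and \eqref{holder}, the limit
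$$
 \nu_\Psi(x,\omega):=\lim_{\rho\downarrow0}\rho^{4-2m}\,n_\Psi(x+\rho\omega/2,x-\rho\omega/2)=N(N-1)\|a_\Psi(x)(\omega)\|^2
$$
exists in $L^1(dx)$. For $q=2$ it equals $n_\Psi(x,x)$. Let
\begin{equation}\label{defA}
 A(\Psi)=\frac{q}{24\pi^3}\int_{\R^3}\int_{S^2}\big(b_q\,\nu_\Psi(x,\omega)\big)^{3/\ell}d\omega\,dx,\qquad b_2=2\pi^2,\quad b_1=16\pi^2 .
\end{equation}

\begin{thm}\label{thm:main}
Let $N\geq2$ and $q\in\{1,2\}$, and let $E$ be an eigenvalue of \eqref{ham} below the essential spectrum. Then $A$ is finite and continuous on $\cE$, and
\begin{equation}\label{main}
 \lim_{M\to\infty}M^{2s}(E_M-E)=\frac1{2s}\min_{\Psi\in\cE,\ \|\Psi\|=1}A(\Psi)^{1+2s}.
\end{equation}
\end{thm}

\noindent\emph{Remarks.}
\begin{enumerate}
\item Inserting the values of $s$, $\ell$ and $b_q$ gives \eqref{law2} and \eqref{law1}.
\item For $q=2$ only singlet pairs enter the constant. Neither pairs of equal spin nor the cusps at the nuclei contribute at this order.
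\item The limit is zero if and only if $\nu_\Psi\equiv0$ for some normalized $\Psi\in\cE$. Section~\ref{sec:ex} gives cases where it is positive. We do not claim positivity for every level of every molecule.
\end{enumerate}

The theorem will follow from a statement about best approximation. Let
$$
 B=H-E+\Lambda(P_-+P_0),\qquad\Lambda=1+2\big(E-\inf\sigma(H)\big).
$$
Then $B$ is strictly positive, and by Hardy's inequality
\begin{equation}\label{BY}
 B=-\Delta+Y,\qquad\|Yw\|\leq C\|w\|_{H^1}.
\end{equation}
Hence $\|w\|_B=\sprod{w}{Bw}^{1/2}$ is equivalent to the $H^1$-norm on $H^1\cap\HH_f$. On this space let
$$
 d_M(w)=\inf\big\{\|w-\Phi\|_B\mid\Phi\in\wedge^N\cV,\ \dim\cV\leq M\big\}.
$$
We have $d_M\leq C\sigma_M$, and $d_M$ is subadditive in the same sense as $\sigma_M$.

\begin{prop}\label{prop:best}
The function $A$ is finite and continuous on $\cE$, and for every $\Psi\in\cE$,
$$
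 \lim_{M\to\infty}M^{2s}d_M(\Psi)^2=A(\Psi)^{1+2s}/(2s).
$$
\end{prop}

We first construct the model. The cusp belonging to $c\in\cK$ is
$$
 k_c(r)=\frac{|r|\,c(r)}{4(m-1)},\qquad\text{which solves}\quad2\Delta_rk_c=\frac{c(r)}{|r|}.
$$
Away from $p=0$, its Fourier transform $\int e^{-ip\cdot r}k_c(r)\,dr$ is
$$
 \hat k_c(p)=-2\pi|p|^{-4}c\quad(q=2),\qquad\hat k_c(p)=4\pi i|p|^{-6}c(p)\quad(q=1).
$$
We set
\begin{align}
 \tau_c(p)&=\frac{N(N-1)}q|p|^2\|\hat k_c(p)\|^2=b_qN(N-1)\|c(p/|p|)\|^2\,|p|^{-\ell},\label{tau}\\
 \alpha(c)&=\frac q{(2\pi)^3}\big|\{p\mid\tau_c(p)>1\}\big|=\frac q{24\pi^3}\int_{S^2}\tau_c(\omega)^{3/\ell}d\omega .\nonumber
\end{align}
Thus $A(\Psi)=\int\alpha(a_\Psi(x))\,dx$.

A \emph{model cusp} is specified by the following data:
\begin{itemize}
\item finitely many disjoint open cubes $Q$, and functions $\zeta_Q\in C_0^\infty(Q,[0,1])$ supported away from the nuclei;
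\item an orbital space $\cS$ of test functions supported away from the nuclei, and vectors $c_Q\in\cK_0\otimes\wedge^{N-2}\cS$.
\end{itemize}
Let $\Gamma_Q=(2\pi/L_Q)\mathbb Z^3\setminus\{0\}$, where $L_Q$ is the side length of $Q$, and define
\begin{equation}\label{model}
\begin{gathered}
 k_Q(r)=\frac1{|Q|}\sum_{p\in\Gamma_Q}\hat k_{c_Q}(p)e^{ip\cdot r},\qquad
 u=\sum_Q\zeta_Q(x_1)\zeta_Q(x_2)k_Q(x_1-x_2),\\
 \Psi'=\binom N2P_fu,\qquad A_+=\sum_Q\alpha(c_Q)|Q|,\qquad A_-=\sum_Q\alpha(c_Q)\int\zeta_Q^4 .
\end{gathered}
\end{equation}
Theorem~\ref{thm:model}, below, states that the lower and upper limits of $2s\,M^{2s}d_M(\Psi')^2$ lie between $A_-^{1+2s}$ and $A_+^{1+2s}$.

\begin{proof}[Proof of Proposition~\ref{prop:best}]
For functions $a:\R^3\to\cK$ let $\|a\|_J=\|a/J|_{r=0}\|_{L^2}$. Then $\|a_\Psi\|_J<\infty$. Since $6/\ell\leq1$, we have $|\alpha(c)-\alpha(c')|\leq C\|c-c'\|^{6/\ell}$. By H\"older's inequality and the decay of $J$,
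\begin{equation}\label{Acont}
 \int|\alpha(a(x))-\alpha(a'(x))|\,dx\leq C\|a-a'\|_J^{6/\ell}.
\end{equation}
This proves that $A$ is finite and continuous.

Next we compare $\Psi$ with a model cusp. Both $\Delta^mk_Q$ and $\Delta^mk_{c_Q}$ are given near $r=0$ by the same distribution supported at the origin, up to a constant, by Poisson summation. More precisely, $\Delta^m(k_Q-k_{c_Q})$ is constant on the open cube $Q-Q$. Hence $k_Q-k_{c_Q}$ is smooth there. Let
$$
 \ph=J^{-1}\sum_Q\zeta_Q(x_1)\zeta_Q(x_2)\,c_Q(r).
$$
This is a test function, antisymmetric in the particles $1$ and $2$, and $J|_{r=0}\tr\ph=a':=\sum_Q\zeta_Q^2c_Q$.

The functions $k_c$ and $\nabla k_c$ are homogeneous of degree at least $m-2$ and smooth for $r\neq0$, so they belong to $H^{m-1}_{\rm loc}$. From $2\Delta_rk_c=c(r)/|r|$ we therefore obtain
$$
 (1-\Delta)(u/J)+\ph/|r|\in H^{m-1}.
$$
By Lemma~\ref{lm:rank}, $u+G(\ph/|r|)$ is negligible. Combining this with Proposition~\ref{prop:pair}, Lemma~\ref{lm:rank} and Lemma~\ref{lm:short}(b), we find
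\begin{equation}\label{compare}
 D(\Psi-\Psi')\leq C\big[(\phi-\ph)/|r|\big]\leq C\|a_\Psi-a'\|_J ,
\end{equation}
with $C$ independent of the model.

Step functions $\sum_Q1_Qc_Q$ with admissible $c_Q$ are dense with respect to $\|\cdot\|_J$. We choose one close to $a_\Psi$ and then choose each $\zeta_Q$ close to $1_Q$ in $L^1$. In view of \eqref{Acont} we can thus achieve, for any $\delta>0$, that $\|a_\Psi-a'\|_J\leq\delta$ and $|A_\pm-A(\Psi)|\leq\delta$. For $0<\theta<1$, subadditivity, \eqref{compare} and Theorem~\ref{thm:model} give
\begin{align*}
 \limsup_{M\to\infty}M^sd_M(\Psi)&\leq(1-\theta)^{-s}\big(A_+^{1+2s}/2s\big)^{1/2}+C\theta^{-s}\delta,\\
 \big(A_-^{1+2s}/2s\big)^{1/2}&\leq(1-\theta)^{-s}\liminf_{M\to\infty}M^sd_M(\Psi)+C\theta^{-s}\delta .
\end{align*}
Now let $\delta\to0$ and then $\theta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathfrak q$ be the quadratic form of $H-E$.

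\emph{Upper bound.} Let $\Psi\in\cE$ be normalized. Choose $\Phi=\Psi+\delta$, built from $M$ orbitals, with $\|\delta\|_B\leq d_M(\Psi)+M^{-1}$. Then $\mathfrak q(\Phi)=\mathfrak q(\delta)\leq\|\delta\|_B^2$ and $\|\Phi\|\to1$. If $n=1$, Proposition~\ref{prop:best} now gives the upper bound.

If $n>1$, let $\gamma>0$ be the distance from $E$ to the next lower eigenvalue, and let $\theta>0$ be small. There are an orbital space $\cV_0$, independent of $M$, and a linear map $\eta\mapsto\eta'$ on $\operatorname{Ran}P_-$ such that $\eta+\eta'\in\wedge^N\cV_0$ and $\|\eta'\|_B\leq\theta\|\eta\|$. For large $M$ the vectors
$$
 z\Phi+\eta+\eta'=z\Psi+\eta+w,\qquad w=z\delta+\eta',\quad z\in\C,
$$
form an $n$-dimensional space built from $M+\dim\cV_0$ orbitals. On $\operatorname{Ran}P_-$ we have $H-E\leq-\gamma$ and $B\geq\gamma$. Therefore
\begin{align*}
 \mathfrak q(z\Psi+\eta+w)&\leq\mathfrak q\big((1-P_-)w\big)-\gamma\|\eta+P_-w\|^2\leq\|w\|_B^2-\tfrac\gamma2\|\eta\|^2\\
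 &\leq(1+\theta)|z|^2\|\delta\|_B^2-\tfrac\gamma4\|\eta\|^2 .
\end{align*}
If the left side is positive, then $\|\eta\|\leq C|z|\,\|\delta\|_B$, and hence $\|z\Psi+\eta+w\|\geq|z|(1-C\|\delta\|_B)$. It follows that $E_{M+\dim\cV_0}-E\leq(1+\theta+o(1))\|\delta\|_B^2$. As $\theta$ and $\Psi$ are arbitrary, the upper bound follows.

\emph{Lower bound.} Choose $\cV_M$ of dimension at most $M$ with $\mu_n(\cV_M)\leq E_M+M^{-2}$. The span of the first $n$ Ritz vectors contains a normalized $\Phi_M$ with $P_-\Phi_M=0$. With $\Psi_M=P_0\Phi_M$ we obtain
\begin{equation}\label{ritz}
 E_M-E+M^{-2}\geq\mathfrak q(\Phi_M)=\|\Phi_M-\Psi_M\|_B^2\geq d_M(\Psi_M)^2 .
\end{equation}
In particular $\|\Psi_M\|\to1$, by the upper bound. Pass to a subsequence along which the lower limit in \eqref{main} is attained and $\Psi_M$ converges to some $\Psi\in\cE$.

By Proposition~\ref{prop:best} and subadditivity, applied to a basis of $\cE$, we have $d_M(w)\leq CM^{-s}\|w\|$ for all $w\in\cE$. With $M'=\lceil\theta M\rceil$ it follows that
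$$
 d_{M+M'}(\Psi)\leq d_M(\Psi_M)+C(\theta M)^{-s}\|\Psi-\Psi_M\| .
$$
Hence $\liminf M^sd_M(\Psi_M)\geq(1+\theta)^{-s}\lim M^sd_M(\Psi)$. We let $\theta\to0$ and use \eqref{ritz} and Proposition~\ref{prop:best}.
\end{proof}

\section{Examples and discussion}\label{sec:ex}

Consider first two electrons with spin and $\sum_kZ_k>1$, for example helium or the hydrogen molecule. The ground state is the singlet times a normalized, continuous, strictly positive function $\psi(x_1,x_2)$. Thus $n_\Psi(x,x)=2\psi(x,x)^2$ and
$$
 E_M-E=\frac{4}{9\pi^2M}\Big(\int\psi(x,x)\,dx\Big)^2\big(1+o(1)\big),
$$
with a strictly positive constant. Here $M$ counts spin orbitals. The integral is invariant under dilations, and in Hartree units the factor $4$ becomes $8$.

The constant in \eqref{law2} is also positive for the ground level of an atom with any fixed $N$ and large $Z$. After rescaling, the repulsion is a relatively bounded perturbation of size $1/Z$. Hence the ground states are close in $H^2$ to those of the non-interacting atom. In the latter the $1s$ orbital $\ph_{1s}$ is doubly occupied, so that $n_\Psi(x,x)\geq2|\ph_{1s}(x)|^4$. By \eqref{holder}, the trace at $r=0$ remains non-zero for large $Z$.

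The proof also shows how to choose the orbitals. In Section~\ref{sec:model} we keep, near the point $x$, the plane waves with $\nu_\Psi(x,p/|p|)\,|p|^{-\ell}$ above a fixed threshold. For $q=2$ the local momentum cutoff is thus proportional to $n_\Psi(x,x)^{1/6}$. For $q=1$ it depends on the direction of $p$ and follows the shape of the exchange hole.

For a prescribed sequence of basis sets, such as the Gaussian families used in \cite{HKKN}, Theorem~\ref{thm:main} provides a lower bound only. This bound applies to every variational method that works within $\wedge^N\cV$. It does not apply to trial functions containing factors $|x_i-x_j|$, and it shows that one must leave $\wedge^N\cV$ in order to beat the rate $1/M$ for helium. We have not estimated the remainder in \eqref{main}.

\section{Optimal orbitals for a model cusp}\label{sec:model}

It remains to analyze the function $\Psi'$ defined in \eqref{model}.

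\begin{thm}\label{thm:model}
For every model cusp,
$$
 \frac{A_-^{1+2s}}{2s}\leq\liminf_{M\to\infty}M^{2s}d_M(\Psi')^2\leq\limsup_{M\to\infty}M^{2s}d_M(\Psi')^2\leq\frac{A_+^{1+2s}}{2s}.
$$
\end{thm}

For the lower bound we need to know that the potential energy can be ignored at high momenta. Let $g$ be the one-particle operator given by the Fourier multiplier $|p|1_{|p|>R}$, and let $g_1$ denote its action on the first particle.

\begin{lemma}\label{lm:high}
For all $R\geq1$ and $w\in H^1\cap\HH_f$, we have $\|w\|_B^2\geq(1-C/R)\,N\|g_1w\|^2$.
\end{lemma}

\begin{proof}
Write $w=w_<+w_>$, where $w_>$ is the part with $|\xi|>R$. Then $\|w_>\|\leq\|\nabla w_>\|/R$. By \eqref{BY} and the equivalence of norms, there is $c_0>0$ with
\begin{align*}
 \|w\|_B^2&\geq c_0\|w_<\|_{H^1}^2+\|\nabla w_>\|^2-C\|w_>\|\big(\|w_>\|_{H^1}+2\|w_<\|_{H^1}\big)\\
 &\geq(1-C'/R)\|\nabla w_>\|^2 .
\end{align*}
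The claim is trivial for $R\leq C'$. Otherwise it follows from $|\xi|^21_{|\xi|>R}\geq\sum_i|p_i|^21_{|p_i|>R}$ and antisymmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
We abbreviate $\hat k_Q=\hat k_{c_Q}$ and $\tau_Q=\tau_{c_Q}$, and we may assume $A_+>0$, since otherwise $\Psi'=0$. The set $\{\tau_Q>1\}$ is bounded and its boundary has measure zero. Counting lattice points gives, as $\lambda\downarrow0$,
\begin{equation}\label{count}
 q\,\#\{p\in\Gamma_Q\mid\tau_Q(p)>\lambda\}=\big(\alpha(c_Q)|Q|+o(1)\big)\lambda^{-3/\ell}.
\end{equation}
Integrating in $\lambda$, and using $\ell/(\ell-3)=1+1/(2s)$, we get
\begin{equation}\label{minsum}
 q\sum_{p\in\Gamma_Q}\min(\tau_Q(p),\lambda)=\Big(\Big(1+\frac1{2s}\Big)\alpha(c_Q)|Q|+o(1)\Big)\lambda^{1-3/\ell}.
\end{equation}

The function $u$ is antisymmetric in the particles $1,2$ and in the particles $3,\dots,N$. For any function $w$ with this symmetry, $\binom N2P_fw=\sum_{i<j}w_{ij}$, where $w_{ij}$ is obtained from $w$ by a signed permutation that moves the pair $(1,2)$ to $(i,j)$. Let $\Pi_j$ be the orthogonal projection onto $\cS$, acting on particle $j$, and let $(e_\sigma)$ be the standard basis of $\C^q$.

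\emph{Upper bound.} Let $k_Q^\lambda$ be the part of the series $k_Q$ with $\tau_Q(p)\leq\lambda$, and let $\delta$ be defined like $u$, with $k_Q^\lambda$ in place of $k_Q$. Since $\tau_Q$ is even, $u-\delta\in\cV^{\otimes N}$ for
$$
 \cV=\cS+\operatorname{span}\big\{\zeta_Qe^{ip\cdot x}e_\sigma\mid p\in\Gamma_Q,\ \tau_Q(p)>\lambda\big\}.
$$
By \eqref{count}, $\dim\cV\leq(A_++o(1))\lambda^{-3/\ell}$. By \eqref{tau}, \eqref{count}, \eqref{minsum} and Parseval's identity,
$$
 \Sigma:=N(N-1)\sum_Q\|\nabla_1k_Q^\lambda\|^2_{L^2(Q\times Q)}=q\sum_Q\sum_{\tau_Q(p)\leq\lambda}\tau_Q(p)=\Big(\frac{A_+}{2s}+o(1)\Big)\lambda^{1-3/\ell}.
$$
The smallest momentum occurring in $k_Q^\lambda$ tends to infinity. Hence
$$
 \eta^2:=\sum_Q\|k_Q^\lambda\|^2_{L^2(Q\times Q)}=o(\Sigma).
$$
The functions $\delta$, $(\nabla_1+\nabla_2)\delta$, and $\nabla_j\delta$ for $j\geq3$ have norm $O(\eta)$. Since $0\leq\zeta_Q\leq1$, we also have $N(N-1)\|\nabla_1\delta\|^2\leq(1+o(1))\Sigma$.

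Let $w=\sum_{i<j}\delta_{ij}$. Then $\|w\|=O(\eta)$ and $\nabla_1w=\sum_{j\geq2}\nabla_1\delta_{1j}+O(\eta)$. For $j\neq k$ we have $\delta_{1k}=\Pi_j\delta_{1k}$, whereas
$$
 \Pi_j\nabla_1\delta_{1j}=-\Pi_j\nabla_j\delta_{1j}+O(\eta)=O(\eta),
$$
because $\Pi_j\nabla_j$ is bounded. The cross terms $\sprod{\nabla_1\delta_{1j}}{\nabla_1\delta_{1k}}$ are therefore $o(\Sigma)$. With \eqref{BY} we conclude that
$$
 \|w\|_B^2=N\|\nabla_1w\|^2+o(\Sigma)\leq(1+o(1))\Sigma .
$$
Since $\Psi'-w\in\wedge^N\cV$, the upper bound follows upon choosing $\lambda=((1+\theta)A_+/M)^{\ell/3}$ and letting first $M\to\infty$ and then $\theta\downarrow0$.

\emph{Lower bound.} We may assume $A_->0$. Fix a large $R$, and let $\Phi\in\wedge^N\cV$ with $\dim\cV\leq M$. All error terms below are uniform in $\cV$ and $\Phi$.

In the function $\Pi_2u$, the particles $2,\dots,N$ lie in the finite-dimensional space $\cS^{\otimes(N-1)}$. Hence its first particle lies in a fixed orbital space $\cS'$, which we choose to contain $\cS$. Let $\Theta$ be the orthogonal projection onto the complement of $g(\cV+\cS')$. Then $\Theta_1g_1$ annihilates $\Phi$, the functions $u_{ij}$ with $i\geq2$, and the functions $\Pi_ju_{1j}$. As $u_{1k}=\Pi_ju_{1k}$ for $k\neq j$, the vectors $\Theta_1g_1u_{1j}$ are mutually orthogonal. By Lemma~\ref{lm:high},
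\begin{equation}\label{twobody}
 \|\Psi'-\Phi\|_B^2\geq(1-C/R)\,N(N-1)\|\Theta_1g_1u\|^2 .
\end{equation}

We now expand in the variable $x_2$. Let $\hat\zeta_Q$ denote the Fourier coefficients of $\zeta_Q$ on $Q$, and for $p\in\Gamma_Q$ let
$$
 u_{Q,p}(x_1)=|Q|^{-1/2}\int_Qe^{ip\cdot x_2}u\,dx_2
 =|Q|^{-1/2}\zeta_Q(x_1)\sum_{p'\in\Gamma_Q}\hat k_Q(p')\hat\zeta_Q(p'-p)e^{ip'\cdot x_1}.
$$
By Bessel's inequality, $\|\Theta_1g_1u\|^2\geq\sum_{Q,p}\|\Theta g\,u_{Q,p}\|^2$.

The function $\hat k_Q$ is smooth away from the origin and homogeneous of degree $-\ell/2-1$, and $\hat\zeta_Q$ decays rapidly. Hence $u_{Q,p}$ differs from $f_{Q,p}\,\hat k_Q(p)$, where
$$
 f_{Q,p}(x)=|Q|^{-1/2}\zeta_Q(x)^2e^{ip\cdot x},
$$
by $O(|p|^{-\ell/2-1})$ in the norm of $H^1$. Moreover $\|(g-|p|)f_{Q,p}\|$ is bounded uniformly in $p$. Thus
$$
 g\,u_{Q,p}=|p|\,f_{Q,p}\,\hat k_Q(p)+O(|p|^{-\ell/2-1}).
$$
The components of $\hat k_Q(p)$ with respect to the first spin are orthogonal and of equal norm. For $q=2$ this holds because the pair is in the singlet state. With \eqref{tau} we obtain
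$$
 N(N-1)\|\Theta g\,u_{Q,p}\|^2\geq\tau_Q(p)\,\vartheta_{Q,p}-C|p|^{-\ell-1},\qquad
 \vartheta_{Q,p}=\sum_\sigma\|\Theta f_{Q,p}e_\sigma\|^2\in[0,q].
$$
Since the left side is non-negative, it follows that for every $\lambda>0$,
\begin{equation}\label{pointwise}
 N(N-1)\|\Theta g\,u_{Q,p}\|^2\geq\min(\tau_Q(p),\lambda)\,\vartheta_{Q,p}-\min\big(q\lambda,C|p|^{-\ell-1}\big).
\end{equation}
The sum of the last term over $Q$ and $p$ is $O(\lambda^{1-3/(\ell+1)})=o(\lambda^{1-3/\ell})$.

We finish as in the proof of the Berezin--Li--Yau inequality \cite{LiYau}. We have
$$
 \vartheta_{Q,p}=\frac q{|Q|}\int\zeta_Q^4-\sum_\sigma\|(1-\Theta)f_{Q,p}e_\sigma\|^2 .
$$
Since the cubes are disjoint and $\zeta_Q\leq1$, Bessel's inequality gives
$$
 \sum_{Q,p,\sigma}\|(1-\Theta)f_{Q,p}e_\sigma\|^2\leq\operatorname{rank}(1-\Theta)\leq M+\dim\cS' .
$$
Summing \eqref{pointwise} and using \eqref{minsum}, we arrive at
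$$
 N(N-1)\|\Theta_1g_1u\|^2\geq\Big(1+\frac1{2s}\Big)A_-\lambda^{1-3/\ell}-\lambda M-o(\lambda^{1-3/\ell}).
$$
For $\lambda=(A_-/M)^{\ell/3}$ the right side equals $\big(A_-^{1+2s}/(2s)+o(1)\big)M^{-2s}$. We insert this into \eqref{twobody} and let first $M\to\infty$ and then $R\to\infty$.
\end{proof}

\end{document}
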